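\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3cm,right=3cm,top=3.5cm,bottom=3.5cm]{geometry}
\usepackage[citecolor=blue,colorlinks=true]{hyperref}
\usepackage{enumitem}
\setenumerate{label={\rm (\alph{*})}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vc}[1]{\mathbf{#1}}
\newcommand{\vm}{\vc{m}}
\newcommand{\vg}{\vc{g}}
\newcommand{\vG}{\vc{G}}
\newcommand{\Div}{\mathrm{div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\D}{\mathrm{d}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\intQ}[1]{\int_Q #1 \dx}
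\newcommand{\Ov}[1]{\overline{#1}}
\newcommand{\prst}{\mathcal{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Fl}{\mathbb{F}}
\newcommand{\St}{\mathcal{O}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Well posedness for full Euler]{Global well posedness and return to equilibrium for the full Euler system driven by transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Euler system of gas dynamics, including the energy equation, on a torus of dimension $N\ge2$. The gas is stirred by a spatially rough solenoidal white noise whose variance is an arbitrarily small multiple of the maximal wave speed. For all bounded initial data with density and temperature bounded away from zero, we construct a weak solution that is global in time with probability one and unique in law. It satisfies the entropy inequality, is H\"older continuous for positive times, and converges uniformly and exponentially fast to thermodynamic equilibrium.
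\end{abstract}

\maketitle

\section{Introduction}

In more than one space dimension, the second law of thermodynamics does not single out a weak solution of the Euler system. De Lellis and Sz\'ekelyhidi \cite{DS} discovered this for isentropic flows. For the full system it was shown by Feireisl et al.\ \cite{FKKM}, and Chiodaroli and Feireisl \cite{CF} proved that the data admitting infinitely many bounded entropy solutions are dense. Classical solutions are unique, but in general they break down in finite time.

Noise cures such defects for linear transport equations, see Flandoli, Gubinelli and Priola \cite{FGP}. Transport noise also prevents blow--up for the Navier--Stokes system with high probability \cite{Agr,FL}, and the rough noise of Kraichnan \cite{Kra} restores uniqueness for several two--dimensional incompressible models \cite{BG,BGM,CM}. For inviscid gases, however, Breit, Feireisl and Hofmanov\'a \cite{BFH} proved ill posedness of the randomly forced isentropic system. Chiodaroli, Feireisl and Flandoli \cite{CFF} then produced infinitely many global entropy solutions of the full system with a scalar multiplicative noise. This leaves the question whether some noise compatible with the laws of thermodynamics can make the full system globally well posed.

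We show that there is such a noise. The system we study is
\begin{equation}\label{I1}
\begin{split}
\D\vr+\Div\vm\dt+\Div(\vr\circ\D\vc{M})&=0,\\
\D\vm+\Div\Big(\frac{\vm\otimes\vm}{\vr}\Big)\dt+\Grad p\dt+\Div(\vm\otimes\circ\,\D\vc{M})&=0,\\
\D E+\Div\Big((E+p)\frac{\vm}{\vr}\Big)\dt+\Div(E\circ\D\vc{M})&=0,
\end{split}
\end{equation}
for a perfect gas,
\[
E=\frac12\frac{|\vm|^2}{\vr}+c_v\vr\vt,\qquad p=\vr\vt,\qquad s=c_v\log\vt-\log\vr,\qquad c_v>0.
\]
Here $\circ$ denotes Stratonovich integration, and $\vc{M}$ is a solenoidal Kraichnan field with H\"older exponent $\alpha$ and intensity $\kappa$. The noise conserves mass, momentum and energy, and formally also entropy. The model case for the intensity is
\begin{equation}\label{I2}
\kappa=\ep\Lambda,\qquad \Lambda=\operatorname*{ess\,sup}_{x}\sqrt{E/\vr}.
\end{equation}
The quantity $\Lambda$ is comparable to the largest characteristic speed. Thus \eqref{I2} is a mixing length law, of the same form as the numerical viscosity of the Lax--Friedrichs scheme, and it respects the scaling $(t,\vr,\vm,E)\mapsto(t/\lambda,\vr,\lambda\vm,\lambda^2E)$ of the Euler system. The length $\ep>0$ is arbitrary and unrelated to the size of the data.

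As in \cite{CFF}, we begin with a random change of time. It turns \eqref{I1} into a system with a linear noise and wave speeds of order at most $1/\ep$. This does not exclude vacuum, and the physical time might remain bounded while the new time tends to infinity. Three further ingredients are needed.

The first is a H\"older estimate for the linear Kraichnan equation with a source in divergence form. The smoothing effect of this equation is known from Coghi and Maurelli \cite{CM}, Galeati, Grotto and Maurelli \cite{GGM}, and Drivas, Galeati and Pappalettera \cite{DGP}, who work with second moments. We need high moments and obtain them by treating $\alpha$ as a small parameter. That point of view goes back to Gaw\c{e}dzki and Kupiainen \cite{GK}; a H\"older estimate of a related kind for autonomous random flows is due to Armstrong, Bou-Rabee and Kuusi \cite{ABK}. The second ingredient is a comparison argument which, together with the minimum entropy principle of Tadmor \cite{Tad}, keeps the density and the temperature positive. The third is a mixing lemma: whatever the state of the gas, a weak noise halves the entropy deficit in a fixed time with a probability bounded from below. As the entropy cannot decrease, the gas relaxes to equilibrium, and this is what makes the solution global in physical time.

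Noise amplitudes that depend on a norm of the solution were used by Bagnara, Maurelli and Xu \cite{BMX} to prevent blow--up of smooth incompressible flows. Their noise is superlinear and does not conserve energy. The noise in \eqref{I1} only stirs the gas, and the data may be discontinuous.

Section \ref{M} contains the definition of the noise and the main theorem. The proof is given in Section \ref{P}: we change the time in Section \ref{R}, treat the linear problem in Section \ref{L}, establish the comparison and mixing lemmas in Sections \ref{F} and \ref{G}, and return to the Euler system in Sections \ref{E}--\ref{C}. Standard facts from stochastic calculus are collected in the Appendix.

\section{Main result}\label{M}

Let $Q=\mathbb{R}^N/2\pi\mathbb{Z}^N$, with Lebesgue measure normalized to one, and let $\Ov{f}$ denote the mean of $f$ over $Q$. We write $U=(\vr,\vm,E)$. The Euler flux $\Fl(U)$ is smooth on the open convex set
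\[
\St=\{U\ |\ \vr>0,\ 2\vr E>|\vm|^2\}.
\]

For $k\in\mathbb{Z}^N\setminus\{0\}$, let $P_k$ be the orthogonal projection onto $k^\perp$ and let $a_k=c_\alpha|k|^{-N-2\alpha}$. For each pair $\pm k$ and each vector $\vc{e}$ of a fixed orthonormal basis of $k^\perp$, we take the two solenoidal fields
\[
\sqrt{2a_k}\,\vc{e}\cos(k\cdot x),\qquad\sqrt{2a_k}\,\vc{e}\sin(k\cdot x).
\]
We enumerate these fields as $\vg_i$, with wave vectors $k_i$, and fix $c_\alpha$ by
\[
\sum_i\vg_i(x)\otimes\vg_i(x)=\sum_{k\ne0}a_kP_k=2\mathbb{I}.
\]
The noise in \eqref{I1} is $\D\vc{M}=\sqrt{\kappa}\sum_i\vg_i\,\D W_i$, where the $W_i$ are independent Wiener processes. Slightly more generally than in \eqref{I2}, we allow
\begin{equation}\label{M1}
\kappa=\kappa[U]=\mathsf{k}(\Lambda),\qquad \mathsf{k}\ \text{locally Lipschitz on}\ (0,\infty),\qquad\mathsf{k}(\Lambda)\ge\ep\Lambda .
\end{equation}
We state the equations in It\^o form; see the Appendix for the conversion.

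\begin{Definition}\label{D1}
A \emph{weak solution} of \eqref{I1} with initial datum $U_0$ consists of a probability basis $\{\Omega,\mathfrak{F},\prst\}$ with a complete right continuous filtration $\{\mathfrak{F}_t\}$, independent $\{\mathfrak{F}_t\}$--Wiener processes $W_i$, and an adapted process $U$, such that the following holds $\prst$--a.s.
\begin{itemize}
\item $U\in C_{\rm weak}([0,\infty);L^2(Q))$ and $U(0)=U_0$. For each $T$, the values of $U$ on $[0,T]\times Q$ lie in a compact subset of $\St$, which may be random.
\item For $\varphi\in C^2(Q)$ and $0\le t_1\le t_2$,
\begin{equation}\label{M2}
\begin{split}
\Big[\intQ{U\varphi}\Big]_{t_1}^{t_2}={}&\int_{t_1}^{t_2}\!\intQ{\big(\Fl(U)\Grad\varphi+\kappa U\Delta\varphi\big)}\dt\\
&+\sum_i\int_{t_1}^{t_2}\!\sqrt\kappa\intQ{U\,\vg_i\cdot\Grad\varphi}\,\D W_i .
\end{split}
\end{equation}
\end{itemize}
The solution is \emph{admissible} if, for $\varphi\ge0$ and every nondecreasing concave $\chi\in C^2(\mathbb{R})$, relation \eqref{M2} holds with ``$\ge$'' when $U$ and $\Fl(U)$ are replaced by $\vr\chi(s)$ and $\chi(s)\vm$.
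\end{Definition}

\begin{Theorem}\label{T1}
Let $N\ge2$. There is $\alpha_0=\alpha_0(N)>0$ with the following property. Let $0<\alpha\le\alpha_0$, $c_v>0$, $\ep>0$, and let $\kappa$ satisfy \eqref{M1}. Let $U_0$ be any measurable function with values in a compact subset of $\St$. Then:
\begin{enumerate}
\item Problem \eqref{I1} has a weak solution on $[0,\infty)$ with datum $U_0$, and all such solutions have the same law.
\item The solution is admissible. Almost surely, it is locally H\"older continuous on $(0,\infty)\times Q$.
\item There is a deterministic $c>0$, depending on the datum only through $\Ov{U}_0$, such that
\[
e^{ct}\,\|U(t)-\Ov{U}_0\|_{L^\infty(Q)}\to0\quad\text{as } t\to\infty,\qquad\prst\text{--a.s.}
\]
\item If $U_0^k\to U_0$ weakly-(*), with values in a common compact subset of $\St$, then the solutions converge in law in $C_{\rm loc}((0,\infty)\times Q)$.
\end{enumerate}
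\end{Theorem}

The theorem covers the wild data of \cite{CF}, and uniqueness holds without any entropy condition. By (b) there are no shocks. By (c) the total entropy nevertheless increases to the largest value allowed by the conservation laws.

\begin{Remark}
Under \eqref{I2}, one may add to \eqref{I1} the terms $-\frac12\vm\circ\D W$ and $-E\circ\D W$ of \cite{CFF}, with an independent Wiener process $W$. The substitution used there, $(\vr,e^{W/2}\vm,e^WE)$ with the time $\int_0^te^{-W/2}$, reduces that system to \eqref{I1}, because $\kappa$ scales in the same way as the flux.
\end{Remark}

\begin{Remark}
Let us state the limits of the result. The choice $\mathsf{k}(\Lambda)=\max\{\kappa_0,\ep\Lambda\}$ gives a linear noise as long as the wave speed stays below an arbitrarily high threshold, but we do not prove global existence for an intensity that is constant throughout. We prove pathwise uniqueness and strong existence only in the time variable of Section \ref{R}. We do not study the limit $\ep\to0$.
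\end{Remark}

\section{Proof of Theorem \ref{T1}}\label{P}

\subsection{Rescaling time}\label{R}

Let $U$ be a weak solution. Its mean is conserved, and $E\le\Lambda^2\vr$, so that
\begin{equation}\label{R0}
\Lambda\ge\Lambda_0:=(\Ov{E}_0/\Ov{\vr}_0)^{1/2}.
\end{equation}
Hence $t\mapsto\int_0^t\kappa$ is a locally bi-Lipschitz bijection of $[0,\infty)$. Let $\theta$ be its inverse. By L\'evy's theorem, the processes $\int_0^{\theta(t)}\sqrt\kappa\,\D W_i$ are independent $\{\mathfrak{F}_{\theta(t)}\}$--Wiener processes. We call them $W_i$ again and write $U$ for $U\circ\theta$. The time change formula \cite[Chapter V]{RY} gives
\begin{equation}\label{R1}
\D U+\Div\frac{\Fl(U)}{\kappa[U]}\dt+\sum_i\vg_i\cdot\Grad U\,\D W_i=\Delta U\dt,\qquad U(0)=U_0 .
\end{equation}
The same argument works in the opposite direction. A global solution of \eqref{R1}, with paths as in Definition \ref{D1}, yields the weak solution $U\circ\theta^{-1}$ of \eqref{I1}, provided that
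\begin{equation}\label{R2}
\theta(t)=\int_0^t\frac{\D t'}{\kappa[U(t')]}\to\infty\quad\text{as }t\to\infty,\qquad\prst\text{--a.s.}
\end{equation}
From now on $t$ denotes the rescaled time.

\subsection{The linear problem}\label{L}

Consider
\begin{equation}\label{L1}
\D V+\Div\vG\dt+\sum_i\vg_i\cdot\Grad V\,\D W_i=(1+\nu)\Delta V\dt,\qquad0\le\nu\le1,
\end{equation}
with a progressively measurable \emph{flux} $\vG$. Solutions are adapted, weakly continuous in $L^2(Q)$, and satisfy \eqref{L1} in the sense of distributions, possibly only up to a stopping time. Vector valued solutions are treated componentwise. The word \emph{bounded}, without qualification, refers to a deterministic bound. Our constants do not depend on the probability basis. Every estimate may therefore be restarted at a stopping time and conditioned on an event known at that time.

We fix
\[
q=40(N+1),\qquad\beta=\tfrac1{40},\qquad 0<\alpha\le\tfrac14 .
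\]
In Section \ref{L}, the constants $c$, $C$ depend only on $N$.

\subsubsection{Quadratic variation}

The sum $\sum_{|k|\ge R}|k|^{-N-2\alpha}$ is comparable to $R^{-2\alpha}/\alpha$ for $R\ge1$. Using also the symmetries of the lattice, we get
\begin{equation}\label{L2}
\begin{gathered}
c_\alpha\le C\alpha,\qquad\sum_{|k|<R}a_k|k|^2\le C\alpha R^{2-2\alpha},\\
\sum_{|k|\ge R}a_kP_k=2d(R)\mathbb{I}\quad\text{with}\quad d(R)\ge cR^{-2\alpha}.
\end{gathered}
\end{equation}
Thus a single dyadic shell carries only a fraction $O(\alpha)$ of the variance of all smaller scales. This is the smallness we exploit.

Let $V-\Ov V=\sum_{j\ge0}V_j$, $V_j=\phi_j*V$, be a smooth Littlewood--Paley decomposition, the spectrum of $\phi_j$ lying in $2^{j-1}<|n|<2^{j+1}$. With $|z|$ the distance to the origin in $Q$,
\[
(1+2^j|z|)^2|\phi_j(z)|+2^{-j}|\Grad\phi_j(z)|\le C\psi_j(z),\qquad\psi_j(z)=\frac{2^{jN}}{(1+2^j|z|)^{N+1}} .
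\]
Put $\lambda_j=2^{(2-2\alpha)j}$ and $d_j=d(2^{j+3})$. For a nonnegative sequence $b$, set
\[
(\mathcal{A}b)_j=\sum_{l\ge0}\min\{2^{l-j},2^{-(l-j)N/2}\}\,b_l .
\]

\begin{Lemma}\label{LL1}
For a scalar function $V\in L^2(Q)$ there are $R_j\ge0$ such that
\begin{equation}\label{L3}
\Gamma_j:=\sum_i|\phi_j*\Div(\vg_iV)|^2\le2(1-d_j)|\Grad V_j|^2+\alpha\lambda_jR_j^2\quad\text{in }Q,
\end{equation}
and $\|R_j\|_{L^r}\le C(\mathcal{A}b)_j$ for $r\in\{2,q\}$, where $b_l=\|V_l\|_{L^r}$. If $\vc{v}$ is a linear combination of the fields $\vg_i$ with $|k_i|=1$, then
\begin{equation}\label{L4}
|\phi_j*\Div(\vc{v}V)-\vc{v}\cdot\Grad V_j|\le C\|\Grad\vc{v}\|_{L^\infty}R_j .
\end{equation}
\end{Lemma}

\begin{proof}
Let $V^\flat=\sum_{l\le j+4}V_l$ and
\[
R_j=C2^{-j}\big(\psi_j*|\Grad V^\flat|^2\big)^{1/2}+C\sum_{l\ge j+5}2^{-(l-j)N/2}\big(\psi_j*V_l^2\big)^{1/2}.
\]
The bound on $\|R_j\|_{L^r}$ follows from the inequalities of Young and Bernstein. By comparing spectra, we see that a block $V_l$ with $l\ge j+5$ contributes to $\phi_j*\Div(\vg_iV)$ only if $|k_i|\ge2^{l-2}\ge2^{j+3}$.

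Fix $x$ and let $\vc{h}(y)=\phi_j(x-y)\Grad V^\flat(y)$, so that $\int_Q\vc{h}=\Grad V_j(x)$. The fields with $|k_i|<2^{j+3}$ contribute to $\Gamma_j(x)$ the amount
\[
\int_Q\int_Q\vc{h}(y)\cdot\mathbb{C}(y-z)\vc{h}(z)\,\D y\,\D z,\qquad\mathbb{C}(z)=\sum_{|k|<2^{j+3}}a_kP_k\cos(k\cdot z).
\]
Here $\mathbb{C}(0)=2(1-d_j)\mathbb{I}$, and \eqref{L2} gives
\[
|\mathbb{C}(y-z)-\mathbb{C}(0)|\le C\alpha\lambda_j4^{-j}(1+2^j|x-y|)^2(1+2^j|x-z|)^2 .
\]
This contribution is therefore at most $2(1-d_j)|\Grad V_j|^2+C\alpha\lambda_j4^{-j}\psi_j*|\Grad V^\flat|^2$.

The fields $\vg_i/\sqrt{a_{k_i}}$ are orthonormal in $L^2$. Hence, for any $\vc{f}\in L^2$,
\[
\sum_{|k_i|\ge R}\Big|\int_Q\vg_i\cdot\vc{f}\,\D y\Big|^2\le C\alpha R^{-N-2\alpha}\|\vc{f}\|_{L^2}^2 .
\]
For $\vc{f}=\vc{h}$ and $R=2^{j+3}$, the right side is at most $C\alpha\lambda_j4^{-j}\psi_j*|\Grad V^\flat|^2$. For $\vc{f}(y)=\Grad\phi_j(x-y)V_l(y)$ and $R=2^{l-2}$, it is at most $C\alpha\lambda_j2^{-(l-j)N}\psi_j*V_l^2$. The triangle inequality in $\ell^2$ now yields \eqref{L3}. Finally, the left side of \eqref{L4} equals $|\int_Q(\vc{v}(y)-\vc{v}(x))\cdot\vc{h}(y)\,\D y|$, which is controlled by the first term of $R_j$.
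\end{proof}

\subsubsection{Moment estimates}

For a process on a random interval $[0,\tau]$, and for a random function $f$, we write
\[
\tn{V}_r=\Big(\Ex\int_0^\tau\|V\|_{L^r}^r\dt\Big)^{1/r},\qquad[f]=\sup_{j\ge0}2^{-j/q}\big(\Ex\|f_j\|_{L^q}^q\big)^{1/q}.
\]
The drift and the damping in the next lemma are needed only in Lemma \ref{LG3}.

\begin{Lemma}\label{LL2}
There is $\alpha_0(N)\in(0,\frac14]$ such that the following holds for $\alpha\le\alpha_0$ and $r\in\{2,q\}$. Let $\mu\ge0$, and let $\vc{v}(t)$ be deterministic fields as in Lemma \ref{LL1} with $\|\Grad\vc{v}\|_{L^\infty}\le\alpha\mu$. Let $V$ have zero mean and solve \eqref{L1}, with $(\vc{v}\cdot\Grad V+\mu V)\dt$ added on the left, up to a bounded stopping time $\tau$. Suppose that $\Ex\int_0^\tau\|V\|_{L^2}^r\dt<\infty$. Then
\begin{align}
\tn{V_j}_r&\le C2^{-j/4}(1+\mu)^{-1/6}\tn{\vG}_r&&\text{if }V(0)=0,\label{L5}\\
\tn{V}_q&\le C[V(0)]&&\text{if }\vG=0,\ r=q.\label{L6}
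\end{align}
\end{Lemma}

\begin{proof}
As $r$ is even, we may write
\[
\intQ{V_j^r}=-(r-1)\intQ{V_j^{r-2}\Grad V_j\cdot\Grad\Delta^{-1}V_j}.
\]
Since $\|\Grad\Delta^{-1}V_j\|_{L^r}\le C2^{-j}\|V_j\|_{L^r}$, H\"older's inequality gives Danchin's inequality \cite{Dan},
\begin{equation}\label{L7}
4^j\intQ{V_j^r}\le C\intQ{V_j^{r-2}|\Grad V_j|^2}.
\end{equation}

The block $V_j$ is a finite dimensional semimartingale. In It\^o's formula for $\int_QV_j^r$, the Laplacian and the quadratic variation together produce
\[
r(r-1)\intQ{V_j^{r-2}\Big(\frac12\Gamma_j-(1+\nu)|\Grad V_j|^2\Big)}\le-c\lambda_j\intQ{V_j^r}+C\alpha\lambda_j\intQ{V_j^{r-2}R_j^2},
\]
by \eqref{L2}, \eqref{L3} and \eqref{L7}. The drift is handled by \eqref{L4} and $\int_QV_j^{r-1}\vc{v}\cdot\Grad V_j=0$. All these terms are integrable on $\Omega\times[0,\tau]$, so the martingale can be removed by localization. Let $b_j=\tn{V_j}_r$. As $b\le\mathcal{A}b$, we obtain
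\[
c(\lambda_j+\mu)b_j^r\le\Ex\|V_j(0)\|_{L^r}^r+C2^jb_j^{r-1}\tn{\vG}_r+C\alpha(\lambda_j+\mu)b_j^{r-2}(\mathcal{A}b)_j^2 .
\]
One of the three terms on the right is at least a third of the left side. Consequently,
\begin{equation}\label{L8}
b\le Cg+C\sqrt\alpha\,\mathcal{A}b,\qquad g_j=\lambda_j^{-1/r}\big(\Ex\|V_j(0)\|_{L^r}^r\big)^{1/r}+\frac{2^j}{\lambda_j+\mu}\tn{\vG}_r .
\end{equation}

The operator $\mathcal{A}$ is bounded for the norm $\sup_j2^{-\xi j}|b_j|$ whenever $-1<\xi<N/2$. We choose $\alpha_0$ so that $C\sqrt\alpha\,\mathcal{A}$ has norm at most $\frac12$ for
\[
\xi\in\Big\{\frac N2-\frac Nq,\ 0,\ -\frac1{2q},\ -\frac14\Big\}.
\]
By Bernstein's inequality and the hypothesis, $b_j=O(2^{j(N/2-N/r)})$. Thus $(C\sqrt\alpha\,\mathcal{A})^nb\to0$, and iteration of \eqref{L8} gives $b\le C\sum_n(C\sqrt\alpha\,\mathcal{A})^ng$. Finally, $\lambda_j\ge2^{3j/2}$, whence $\lambda_j+\mu\ge c2^{5j/4}(1+\mu)^{1/6}$. The choice $\xi=-\frac14$ gives \eqref{L5}. The choice $\xi=-\frac1{2q}$ and summation over $j$ give \eqref{L6}.
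\end{proof}

We assume $\alpha\le\alpha_0$ from now on.

\subsubsection{Solvability and H\"older continuity}

We shall often use a cut--off in time. If $V$ has zero mean and solves \eqref{L1}, and if $\zeta\in C^1[0,\infty)$ vanishes at $0$, then $\zeta V$ solves \eqref{L1} with zero datum and the flux
\begin{equation}\label{L9}
\zeta\vG-\zeta'\Grad\Delta^{-1}V .
\end{equation}

\begin{Proposition}\label{PL}
Let $V_0$ be $\mathfrak{F}_0$--measurable with $\Ex\|V_0\|_{L^\infty}^q<\infty$, and let $\vG\in L^q(\Omega\times(0,T)\times Q)$. Then \eqref{L1} has a solution $V^\nu=Z^\nu+Y^\nu$ on $[0,T]$ with the following properties.
\begin{itemize}
\item $Z^\nu$ has datum $V_0$ and zero flux. It takes values in the closed convex hull of the essential range of $V_0$, and $tZ^\nu\in C^\beta([0,T]\times Q)$ a.s.
\item $Y^\nu$ has zero datum and flux $\vG$, and
\begin{equation}\label{L10}
\Ex\|Y^\nu\|_{C^\beta([0,T]\times Q)}^q\le C\,\Ex\int_0^T\|\vG\|_{L^q}^q\dt .
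\end{equation}
\item Any solution on $[0,\tau]$, $\tau\le T$, with datum $V_0$ and $\tn{V}_2<\infty$ agrees there with $V^\nu$.
\item If $V_0$ and $\vG$ are bounded, then $Y^\nu\to Y^0$ and $tZ^\nu\to tZ^0$ in $L^2(\Omega;C([0,T]\times Q))$ as $\nu\to0$.
\end{itemize}
\end{Proposition}

\begin{proof}
Uniqueness follows from \eqref{L5} with $r=2$.

Suppose first that $\nu>0$ and that $V_0$, $\vG$ are bounded. Extend $\vG$ by zero for $t>T$ and take the variational solutions described in the Appendix. Formula \eqref{A1} with $\varphi=1$ shows that $\int_Q\eta(Z^\nu)$ is nonincreasing for convex $\eta$. This proves the assertion on the range. The same formula gives
\begin{equation}\label{L11}
\|V^\nu(t)\|_{L^2}^2+2\nu\int_0^t\|\Grad V^\nu\|_{L^2}^2=\|V_0\|_{L^2}^2+2\int_0^t\!\int_Q\vG\cdot\Grad V^\nu .
\end{equation}
In particular $\|Y^\nu\|_{L^2}$ is bounded, and Lemma \ref{LL2} applies to $Y=Y^\nu$. Let $S=\tn{\vG}_q$, all norms being taken over $(0,\infty)$. Then $\tn{Y_j}_q\le C2^{-j/4}S$, and Lemma \ref{LL1} yields $\tn{\Gamma_j^{1/2}}_q\le C2^jS$. For $h\le1$, the equation for $Y_j$ and the Burkholder--Davis--Gundy inequality give $\tn{Y_j(\cdot+h)-Y_j}_q\le Ch^{1/2}4^jS$. Therefore
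\[
\tn{Y(\cdot+h,\cdot+z)-Y}_q\le CS\sum_j\min\big\{2^{-j/4},\,h^{1/2}4^j+|z|2^j\big\}\le CS(h+|z|)^{1/18}.
\]
It follows that the norm of $Y$ in $L^q(\Omega;W^{1/20,q}((0,\infty)\times Q))$ is at most $CS$. Since $\frac1{20}-\frac{N+1}q=\beta$, Sobolev's embedding proves \eqref{L10}. By \eqref{L9}, $tZ^\nu$ is also bounded in $L^q(\Omega;C^\beta([0,T]\times Q))$, uniformly in $\nu$.

Next we let $\nu\to0$. In $L^2(\Omega\times(0,T)\times Q)$, the family $V^\nu$ is bounded, and so is $\nu\Grad V^\nu$ by \eqref{L11}. Hence $\nu\Grad V^\nu\to0$ weakly. Multiplying \eqref{L11} by $\nu$, we see that this convergence is strong. Now $V^\nu$ solves the inviscid equation with the flux $\vG-\nu\Grad V^\nu$, so it is Cauchy in $L^2$ by \eqref{L5}. This applies to $Y^\nu$ and $Z^\nu$ separately. The H\"older bounds upgrade the convergence to the one claimed, and all the assertions pass to the limit. Weak continuity of $Z^0$ at $t=0$ follows from the equation.

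For general $\vG$ we use \eqref{L10} and density. For general $V_0$ we localize on the events $\{\|V_0\|_{L^\infty}\le n\}$.
\end{proof}

\subsection{Lipschitz fluxes}\label{F}

\begin{Proposition}\label{PF}
Let $\mathcal{G}(\omega,t,\cdot):L^\infty(Q)\to L^\infty(Q)$ be bounded and Lipschitz, uniformly in $(\omega,t)$, and suppose it preserves progressive measurability. For a bounded $\mathfrak{F}_0$--measurable datum, equation \eqref{L1} with $\vG=\mathcal{G}(V)$ has a global solution $V^\nu=Z^\nu+Y^\nu$. Any bounded solution up to a stopping time agrees with it.

If, moreover, $\mathcal{G}(V)(x)=\Phi(\omega,t,x,V(x))$ with $\Phi$ bounded and uniformly Lipschitz in the last variable, then $Y^\nu\to Y^0$ in $L^2(\Omega;C([0,T]\times Q))$.
\end{Proposition}

\begin{proof}
Let $\mathcal{S}^\nu\vG$ denote the solution of \eqref{L1} with zero datum. We have to solve $Y=\mathcal{S}^\nu\mathcal{G}(Z^\nu+Y)$. By \eqref{L10},
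\begin{equation}\label{F1}
\Ex\sup_{[0,t]\times Q}|\mathcal{S}^\nu\vG|^q\le C\int_0^t\Ex\|\vG\|_{L^q}^q .
\end{equation}
Existence follows by Picard iteration. Uniqueness up to $\tau$ follows from Gronwall's lemma after multiplying the fluxes by $1_{t<\tau}$.

For the last claim, set $\widetilde Y^\nu=\mathcal{S}^\nu\Phi(V^0)$. By Proposition \ref{PL}, $\widetilde Y^\nu\to Y^0$. Moreover,
\[
|\Phi(V^\nu)-\Phi(V^0)|\le C|Y^\nu-\widetilde Y^\nu|+|\Phi(Z^\nu+\widetilde Y^\nu)-\Phi(V^0)| .
\]
The last term is bounded and tends to zero in measure, hence in $L^q$. Thus $Y^\nu-\widetilde Y^\nu\to0$ by \eqref{F1} and Gronwall's lemma.
\end{proof}

From now on $\nu=0$ unless stated otherwise. Let $T_M(z)=\max\{-M,\min\{z,M\}\}$.

\begin{Corollary}\label{CF}
Let $\vc{b}$ be a bounded progressively measurable vector field. Let $f$ be the scalar solution of \eqref{L1} with a bounded datum and the flux $\vc{b}\,T_M(f)$. If $f(0)\ge0$, then $f\ge0$. If $\Div\vc{b}=0$ and $|f(0)|\le M$, then $|f|\le M$.
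\end{Corollary}

\begin{proof}
By Proposition \ref{PF}, it suffices to consider $\nu>0$. Formula \eqref{A1} gives
\[
\frac{\D}{\D t}\intQ{\eta(f)}=\intQ{\eta''(f)\big(T_M(f)\,\vc{b}\cdot\Grad f-\nu|\Grad f|^2\big)} .
\]
Take $\eta(z)=0$ for $z\ge0$ and $\eta''(z)=\min\{|z|,1\}$ for $z<0$. Then $z^2\eta''\le C\eta$, so the right side is at most $C\nu^{-1}\int_Q\eta(f)$. Gronwall's lemma proves the first claim. If $\Div\vc{b}=0$, the term containing $\vc{b}$ vanishes, and we take a convex $\eta\ge0$ with zero set $[-M,M]$.
\end{proof}

\subsection{Fluxes of linear growth}\label{G}

In this section $B$ is an arbitrary constant. It will be of order $1/\ep$.

\begin{Lemma}\label{LG1}
Let $w$ be a vector valued solution of \eqref{L1} up to a stopping time $\tau$, with $|w(0)|\le M$ and $|\vG|\le B|w|$. Suppose that a.s.\ $w\in L^\infty((0,T\wedge\tau)\times Q)$. Then
\[
\Ex\sup_{t\le T\wedge\tau}\|w(t)\|_{L^\infty}^q\le C(B,T)M^q .
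\]
\end{Lemma}

\begin{proof}
Stop $w$ when $\|w\|_{L^\infty}$ exceeds $n$, and write $w=Z+Y$ as in Proposition \ref{PL}. Since $|Z|\le M$, estimate \eqref{F1} and Gronwall's lemma give the bound uniformly in $n$.
\end{proof}

\begin{Lemma}\label{LG2}
Let $f$ be a bounded scalar solution of \eqref{L1} up to a stopping time $\tau$, with $f(0)\ge1$ and flux $\vc{b}f$, where $|\vc{b}|\le B$. There is $a=a(B)<1$ such that
\[
\prst\Big(\operatorname*{ess\,inf}_{(0,T\wedge\tau)\times Q}f<2^{-k}\Big)\le e^Ta^k,\qquad k=1,2,\dots
\]
\end{Lemma}

\begin{proof}
Put $\vc{b}=0$ after $\tau$. Let $\sigma_k=\inf\{t\le\tau\,|\operatorname{ess\,inf}f(t)<2^{-k}\}$, with $\inf\emptyset=\infty$. Let $y$ be the solution with datum $1$ and flux $\vc{b}\,T_2(y)$, and let $\sigma$ be the first time at which $\|y-1\|_{L^\infty}=\frac12$. By \eqref{F1}, $\prst(\sigma\le h)\le CB^qh\le\frac12$ for some $h=h(B)>0$.

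Up to $\sigma\wedge\tau$, the difference $f-y$ is a bounded solution with flux $\vc{b}(f-y)$ and a nonnegative datum. By uniqueness and Corollary \ref{CF} with $M$ large, $f\ge y\ge\frac12$ on this interval. Thus $\sigma_1\ge\sigma$, and $\Ex e^{-\sigma_1}\le a:=\frac12(1+e^{-h})$. By weak continuity, $f(\sigma_k)\ge2^{-k}$ whenever $\sigma_k<\infty$. Restarting the argument for $2^kf$ at $\sigma_k$, we get $\Ex e^{-\sigma_k}\le a^k$ by induction. Chebyshev's inequality concludes the proof.
\end{proof}

The next lemma is the key to global existence. Its conclusions are uniform over all fluxes, however they may react to the noise.

\begin{Lemma}[Mixing]\label{LG3}
Let $w$ be as in Lemma \ref{LG1} with $\tau=T=3$. Suppose that $\Ov w=0$ and that $\|w(t)\|_{L^1}\le1$ on $[0,3]$. Then
\begin{equation}\label{G1}
\Ex\|w\|_{C^\beta([1,3]\times Q)}^q\le C(B).
\end{equation}
Moreover, for each $\delta>0$ there is $p_0=p_0(B,\delta,\alpha)>0$ such that
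\begin{equation}\label{G2}
\prst\big(\|w(3)\|_{L^\infty}\le\delta\big)\ge p_0 .
\end{equation}
Neither constant depends on the bound for $w(0)$.
\end{Lemma}

\begin{proof}
\emph{Step 1: a universal bound.} Let $S=\|t^qw\|_{C^\beta([0,3]\times Q)}$. By \eqref{L9} and \eqref{L10},
\[
\Ex S^q\le C(B)\,\Ex\int_0^3t^{q(q-1)}\|w\|_{L^q}^q\dt\le C(B)\,\Ex\int_0^3\big(t^q\|w\|_{L^\infty}\big)^{q-1}\dt\le C(B)\,\Ex S^{q-1}.
\]
The second expression is finite by Lemma \ref{LG1}. Hence $\Ex S^q\le C(B)$, which proves \eqref{G1}.

In particular, there is $M=M(B)$ such that, with probability at least $\frac12$, $w(1)$ belongs to
\[
\mathcal{K}=\{f\ |\ \Ov f=0,\ \|f\|_{C^\beta(Q)}\le M\}.
\]
We condition on this event and shift the time by one. Thus we assume $w(0)\in\mathcal{K}$ and estimate $w(2)$.

\emph{Step 2: a mixing flow.} Let $\delta'>0$ and $J>1$ be given. Consider the shear $x_l\mapsto x_l+A\sin x_{l+1}$, with indices modulo $N$. By the Riemann--Lebesgue lemma, composition with this map converges as $A\to\infty$, in the weak operator topology of $L^2(Q)$, to averaging in $x_l$. Multiplication of operators is separately continuous in that topology. The weak closure of the group generated by the shears therefore contains the product of these averages, which is $f\mapsto\Ov f$. As $\mathcal{K}$ is compact in $L^2$, there is a finite composition $X$ of shears such that
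\begin{equation}\label{G3}
\sum_{|n|\le J}\Big|\intQ{f(x)e^{-\mathrm{i}n\cdot X(x)}}\Big|\le\delta'\quad\text{for all }f\in\mathcal{K}.
\end{equation}
The map $X$ is the time--one flow of a field $\vc{v}(t,x)$ that is piecewise constant in time and is a combination of the $\vg_i$ with $|k_i|=1$. For $0<h\le\frac12$, put $\vc{v}_h=h^{-1}\vc{v}(t/h,x)$ if $t\le h$, and $\vc{v}_h=0$ otherwise.

Write $\vc{v}_h=\sum_iu_i(t)\vg_i$. By Girsanov's theorem, the $W_i-\int_0^tu_i$ are Wiener processes under an equivalent measure $\prst'$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{G4}
\prst(D)\ge\prst'(D)^2\exp\Big(-\sum_i\int_0^hu_i^2\dt\Big)\quad\text{for every event }D .
\end{equation}
From now on we work under $\prst'$, with the shifted Wiener processes. Then $w$ solves \eqref{L1} with the flux $\vG+w\otimes\vc{v}_h$, and its supremum has a finite moment of order $q$ by Lemma \ref{LG1}.

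\emph{Step 3: the solution follows the flow.} By Corollary \ref{CF}, there is a solution $z$ with datum $w(0)$ and flux $z\otimes\vc{v}_h$ whose components are bounded by $M$. Let $y=w-z$ and $\mu=\|\Grad\vc{v}\|_{L^\infty}/(\alpha h)$. We may assume $\vc{v}\ne0$. We apply \eqref{L5} to $e^{-\mu t}y$ on $[0,2h]$ and note that $\mu h$ does not depend on $h$. This gives
\[
\tn{y}_q\le C(\vc{v},\alpha)\,h^{1/6}B\big(\tn{y}_q+Mh^{1/q}\big).
\]
Hence $\tn{y}_q^q=o(h)$ as $h\to0$, uniformly in $w$. There is therefore a deterministic $t_1\in[h,2h]$ with $\Ex'\|y(t_1)\|_{L^q}^q=o(1)$.

We test the equation for $z$ with the solution $\varphi$ of $\partial_t\varphi+\vc{v}_h\cdot\Grad\varphi=0$ that equals $e^{-\mathrm{i}n\cdot x}$ for $t\ge h$. Its spatial derivatives are bounded uniformly in $h$, and $\varphi(0)=e^{-\mathrm{i}n\cdot X}$. Thus, for $|n|\le J$,
\[
\intQ{z(t_1)e^{-\mathrm{i}n\cdot x}}=\intQ{w(0)e^{-\mathrm{i}n\cdot X}}+O(\sqrt h)\quad\text{in }L^q(\Omega).
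\]
For the blocks of $z(t_1)$ with $2^{j+1}\le J$ we use this relation and \eqref{G3}. For the other blocks we use the bound by $M$. We obtain, uniformly in $w$,
\begin{equation}\label{G5}
[w(t_1)]\le CMJ^{-1/q}+C\delta'+o(1),
\end{equation}
where $C$ depends only on the dimensions.

\emph{Step 4: from weak to uniform smallness.} On $[t_1,2]$ we have $\vc{v}_h=0$. We decompose $w=Z+Y$ as in Proposition \ref{PL}, starting at $t_1$. By \eqref{L6}, $\tn{Z}_q\le C[w(t_1)]$. As $|\vG|\le B(|Z|+|Y|)$, estimate \eqref{F1} and Gronwall's lemma give $\tn{w}_q\le C(B)[w(t_1)]$. Finally, \eqref{L9} with $\zeta=t-t_1$ and \eqref{L10} yield
\[
\Ex'\|w(2)\|_{L^\infty}^q\le C(B)[w(t_1)]^q .
\]
In \eqref{G5} we first choose $J$ and $\delta'$, which determine $\vc{v}$, and then $h$, so that the right side above is at most $\delta^q/2$. These choices depend only on $B$, $\delta$ and $\alpha$. Then $\prst'(\|w(2)\|_{L^\infty}\le\delta)\ge\frac12$, and \eqref{G2} follows from \eqref{G4}.
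\end{proof}

\subsection{The rescaled Euler system}\label{E}

\subsubsection{Local solutions}

Choose compact convex sets $K_n$, $n\ge0$, exhausting $\St$, such that $K_n\subset\operatorname{int}K_{n+1}$ and $U_0$ takes values in $K_0$. Let $\pi_n$ be the nearest point projection onto $K_{n+1}$. The functional
\[
\mathcal{G}_n(U)=\Fl(\pi_nU)/\kappa[\pi_nU]
\]
satisfies the hypotheses of Proposition \ref{PF}. For $n\ge1$, let $U^n=Z+Y^n$ be the corresponding solution, and let $\tau_n$ be the infimum of the times at which its essential range is not contained in $K_n$. The functions with values in $K_n$ form a weakly closed set, so $\tau_n$ is a stopping time. It is positive a.s., since $Z\in K_0$ and $Y^n$ is continuous with $Y^n(0)=0$.

By uniqueness, $U^{n+1}=U^n$ on $[0,\tau_n]$. This defines a solution $U$ of \eqref{R1} up to each $\tau_n$, locally H\"older continuous for $t>0$. If $\tau_n<\infty$, then $U(\tau_n)$ takes a value on $\partial K_n$. Any other solution of \eqref{R1} agrees with $U^n$ until it leaves $K_n$. Thus pathwise uniqueness holds.

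\subsubsection{Entropy}

Let $\chi$ be as in Definition \ref{D1}. The function $S=\vr s$ is concave on $\St$, with a negative definite Hessian. The function $\vr\chi(S/\vr)$ is concave in $(\vr,S)$ and nondecreasing in $S$. Hence $\eta=-\vr\chi(s)$ is convex in $U$. It is an entropy of the Euler system, with flux $-\chi(s)\vm$.

Fix $n$ and $T$. We freeze the intensity by setting $\Phi(t,V)=\Fl(\pi_nV)/\kappa[\pi_nU^n(t)]$. Let $V^\nu=Z^\nu+Y^\nu$ be the solutions of Proposition \ref{PF} with this flux and the datum $U_0$, so that $V^0=U^n$. Along a sequence $\nu\to0$, we have a.s.\ $Y^\nu\to Y^0$ and $tZ^\nu\to tZ^0$ uniformly on $[0,T]\times Q$. It follows that, a.s., $V^\nu$ takes values in $K_{n+1}$ on $[0,T\wedge\tau_n]$ for all small $\nu$. Indeed, near $t=0$ we use $Z^\nu\in K_0$ and the smallness of $Y^\nu$; away from $t=0$ we use uniform convergence.

We apply \eqref{A1} to a compactly supported $C^2$ function equal to $\eta$ near $K_{n+1}$, with $\varphi\ge0$. While $V^\nu\in K_{n+1}$, the dissipation term is nonpositive, and the chain rule gives
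\[
\intQ{\Grad\big(\varphi\eta'(V^\nu)\big):\Fl(V^\nu)}=-\intQ{(\chi(s)\vm)(V^\nu)\cdot\Grad\varphi}.
\]
The remaining terms converge uniformly in time, in probability. We obtain the entropy inequality of Definition \ref{D1}, written in the rescaled time, for all $0\le t_1\le t_2\le\tau_n$.

In particular, $\int_Q\vr s$ is nondecreasing. With $\underline s=\operatorname{ess\,inf}s(U_0)$, the choice $\varphi=1$ and $\chi(s)=-(\underline s-s)_+^3$ gives the minimum principle
\begin{equation}\label{E1}
s\ge\underline s .
\end{equation}

\subsubsection{Absence of vacuum and of blow--up}

We have $|\vm|\le\sqrt{2\vr E}$ and $c_vp\le E$. Consequently,
\begin{equation}\label{E2}
|\Fl(U)|\le C\sqrt{E/\vr}\,|U|\quad\text{on }\St .
\end{equation}
By \eqref{M1}, the flux in \eqref{R1} is bounded by $C\ep^{-1}|U|$, and Lemma \ref{LG1} applies to $U$ up to $\tau_n$. The flux of the density is $\vc{b}\vr$ with $|\vc{b}|\le\sqrt2/\ep$, and Lemma \ref{LG2} applies to $\vr/\operatorname{ess\,inf}\vr_0$.

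Given $T$ and $\delta>0$, there is therefore $M$, independent of $n$, such that with probability at least $1-\delta$ the values of $U$ on $[0,T\wedge\tau_n]$ lie in
\[
\{U\in\St\ |\ |U|\le M,\ \vr\ge1/M,\ s\ge\underline s\}.
\]
Here we used \eqref{E1}. This set is a compact subset of $\St$, so it lies in the interior of $K_n$ for large $n$. Hence $\prst(\tau_n\le T)\le\delta$ for large $n$. We conclude that $\tau_n\to\infty$ a.s., and \eqref{R1} has a unique global solution. It is a measurable function of $(W_i)$, as the construction can be carried out on the canonical Wiener space.

\subsection{Return to equilibrium}\label{Q}

The difference $w=U-\Ov{U}_0$ has zero mean and solves \eqref{L1} with the flux
\[
\vG=\big(\Fl(U)-\Fl(\Ov{U}_0)\big)/\kappa[U].
\]
Smoothness of $\Fl$ near $\Ov{U}_0$, and \eqref{E2} away from it, give
\[
|\Fl(U)-\Fl(\Ov{U}_0)|\le C(1+\Lambda)|w|.
\]
By \eqref{M1} and \eqref{R0}, we have $|\vG|\le B|w|$ with $B=C(1+\Lambda_0^{-1})/\ep$. Here and below, the constants depend on the datum only through $\Ov{U}_0$.

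Let $\eta=-\vr s$, and consider the truncated entropy deficit
\[
H(t)=\min\Big\{1,\intQ{\big(\eta(U(t))-\eta(\Ov{U}_0)-\eta'(\Ov{U}_0)\cdot w(t)\big)}\Big\}.
\]
It is nonincreasing, since $\Ov w=0$. The integrand is comparable to $|w|^2$ near $w=0$ and, by convexity, is at least $c\min\{|w|^2,|w|\}$ everywhere. Moreover, $\|w\|_{L^1}\le C$ by conservation of mass and energy. It follows that
\begin{equation}\label{Q1}
\|w\|_{L^1}\le C_0\sqrt H,\qquad H\le C_1\|w\|_{L^\infty}^2 .
\end{equation}

Let $n$ be a nonnegative integer. If $H(n)=0$, then $w$ vanishes after time $n$. Otherwise we consider
\[
\frac{w(n+\cdot)}{C_0\sqrt{H(n)}} .
\]
By \eqref{Q1} and the monotonicity of $H$, this process satisfies the hypotheses of Lemma \ref{LG3}, conditionally on any event of $\mathfrak{F}_n$ on which $1/H(n)$ and $w(n)$ are bounded. Choose $\delta$ so that $C_1C_0^2\delta^2=\frac12$. Then \eqref{G2} gives
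\[
\prst\big(H(n+3)\le\tfrac12H(n)\,\big|\,\mathfrak{F}_n\big)\ge p_0 .
\]
On the complementary event we still have $H(n+3)\le H(n)$. Hence
\[
\Ex H(n+3)\le(1-p_0/2)\,\Ex H(n).
\]
Combining this with \eqref{G1}, we find $c_1>0$ such that
\[
\Ex\sup_{n+1\le t\le n+3}\|w(t)\|_{L^\infty}^q\le C\,\Ex H(n)^{q/2}\le C\,\Ex H(n)\le Ce^{-2qc_1n}.
\]
We multiply by $e^{qc_1n}$ and sum over $n$ to conclude that
\begin{equation}\label{Q2}
e^{c_1t}\|U(t)-\Ov{U}_0\|_{L^\infty}\to0\qquad\prst\text{--a.s.}
\end{equation}

\subsection{Back to the physical time}\label{C}

By \eqref{Q2}, $\kappa[U(t)]\to\mathsf{k}(\Lambda_0)$, so that $\theta(t)/t\to1/\mathsf{k}(\Lambda_0)$. This proves \eqref{R2}, and $U\circ\theta^{-1}$ is a global weak solution of \eqref{I1}. By Section \ref{R} and pathwise uniqueness for \eqref{R1}, every weak solution is the same measurable function of a sequence of independent Wiener processes. This proves (a). The entropy inequality is invariant under the time change, and $\theta$ is locally bi-Lipschitz, which gives (b). Assertion (c) follows from \eqref{Q2}, with any $c<c_1\mathsf{k}(\Lambda_0)$.

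It remains to prove (d). We choose $K_0$ containing the values of all the data, and solve \eqref{R1} for all of them with the same Wiener processes. Let $Z_k$ and $Z$ be the solutions of \eqref{L1} with zero flux and data $U_0^k$ and $U_0$. Weak-(*) convergence implies that the means converge and that $[U_0^k-U_0]\to0$. By \eqref{L6}, \eqref{L9} and \eqref{L10},
\[
t(Z_k-Z)\to0\quad\text{in }L^q(\Omega;C([0,T]\times Q)).
\]
Let $Z_k+Y_k$ and $Z+Y$ be the solutions with the flux $\mathcal{G}_{n+1}$. Their fluxes differ by at most
\[
C\|Y_k-Y\|_{L^\infty}+C\min\{1,\|Z_k-Z\|_{L^\infty}\}.
\]
Thus $Y_k\to Y$ in $L^q(\Omega;C([0,T]\times Q))$, by \eqref{F1} and Gronwall's lemma.

As in the proof of the entropy inequality, the probability that $\tau_n>T$ while $Z_k+Y_k$ leaves $K_{n+1}$ before $T$ tends to zero as $k\to\infty$. Since $\tau_n\to\infty$, the solutions of \eqref{R1} converge in probability, locally uniformly on $(0,\infty)\times Q$. Their clocks $\theta$, and the inverses of these clocks, converge in probability locally uniformly on $[0,\infty)$. This gives (d), and the proof of Theorem \ref{T1} is complete.

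\section{Appendix}

\emph{Stratonovich form.} Let $M_i=\int_0^t\sqrt\kappa\,\D W_i$. The equation, tested with $\vg_i\cdot\Grad\varphi$, shows that $\int_QU\vg_i\cdot\Grad\varphi\dx$ is a semimartingale and that
\[
\Big(\intQ{U\vg_i\cdot\Grad\varphi}\Big)\circ\D M_i=\Big(\intQ{U\vg_i\cdot\Grad\varphi}\Big)\D M_i+\frac\kappa2\intQ{U(\vg_i\cdot\Grad)^2\varphi}\dt .
\]
We have $\vg_i\cdot\Grad\vg_i=0$ and $\sum_i\vg_i\otimes\vg_i=2\mathbb{I}$. The corrections therefore add up to $\kappa\int_QU\Delta\varphi\dx\dt$, as in \eqref{M2}.

\emph{The viscous problem.} For $V\in W^{1,2}(Q)$ we have $\sum_i\|\vg_i\cdot\Grad V\|_{L^2}^2=2\|\Grad V\|_{L^2}^2$, so \eqref{L1} is coercive when $\nu>0$. Let the datum belong to $L^2(\Omega\times Q)$ and let $\vG\in L^2(\Omega\times(0,T)\times Q)$. By the theory of Krylov and Rozovskii \cite{KR}, there is a unique solution
\[
V\in L^2\big(\Omega;C([0,T];L^2(Q))\cap L^2(0,T;W^{1,2}(Q))\big).
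\]
Let $\eta\in C^2$ have bounded second derivatives, and let $\varphi\in C^2(Q)$. We mollify $V$ in $x$, apply It\^o's formula, and remove the mollification, which the above regularity permits. The result is
\begin{equation}\label{A1}
\begin{split}
\D\intQ{\eta(V)\varphi}={}&\intQ{\Big(\Grad\big(\varphi\eta'(V)\big):\vG+(1+\nu)\eta(V)\Delta\varphi\Big)}\dt\\
&-\nu\sum_{l=1}^N\intQ{\varphi\,\partial_lV\cdot\eta''(V)\partial_lV}\dt+\sum_i\intQ{\eta(V)\,\vg_i\cdot\Grad\varphi}\,\D W_i .
\end{split}
\end{equation}
The quadratic variation cancels all the dissipation except the part proportional to $\nu$. This is why the usual parabolic estimates cannot replace Lemma \ref{LL2}.

\begin{thebibliography}{99}

\bibitem{Agr} A.~Agresti. On the absence of blow-up in the 3D Navier--Stokes equations with transport noise. arXiv:2607.15140.

\bibitem{ABK} S.~Armstrong, A.~Bou-Rabee, and T.~Kuusi. Superdiffusion and anomalous regularization in self-similar random incompressible flows. arXiv:2601.22142.

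\bibitem{BG} M.~Bagnara and L.~Galeati. Refined uniqueness results for 2D Euler and gSQG with rough Kraichnan noise. arXiv:2601.05982.

\bibitem{BGM} M.~Bagnara, L.~Galeati, and M.~Maurelli. Regularization by rough Kraichnan noise for the generalised SQG equations. arXiv:2405.12181.

\bibitem{BMX} M.~Bagnara, M.~Maurelli, and F.~Xu. No blow-up by nonlinear It\^o noise for the Euler equations. \emph{Electron. J. Probab.} 30, 2025.

\bibitem{BFH} D.~Breit, E.~Feireisl, and M.~Hofmanov\'a. On solvability and ill-posedness of the compressible Euler system subject to stochastic forces. \emph{Anal. PDE} 13:371--402, 2020.

\bibitem{CF} E.~Chiodaroli and E.~Feireisl. Glimm's method and density of wild data for the Euler system of gas dynamics. arXiv:2304.14716.

\bibitem{CFF} E.~Chiodaroli, E.~Feireisl, and F.~Flandoli. Ill posedness for the full Euler system driven by multiplicative white noise. \emph{Indiana Univ. Math. J.} 70, 2021.

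\bibitem{CM} M.~Coghi and M.~Maurelli. Existence and uniqueness by Kraichnan noise for 2D Euler equations with unbounded vorticity. \emph{Nonlinearity} 39, 2026.

\bibitem{Dan} R.~Danchin. Poches de tourbillon visqueuses. \emph{J. Math. Pures Appl.} 76:609--647, 1997.

\bibitem{DS} C.~De Lellis and L.~Sz\'ekelyhidi, Jr. On admissibility criteria for weak solutions of the Euler equations. \emph{Arch. Ration. Mech. Anal.} 195:225--260, 2010.

\bibitem{DGP} T.~D. Drivas, L.~Galeati, and U.~Pappalettera. Anomalous dissipation and regularization in isotropic Gaussian turbulence. arXiv:2509.10211.

\bibitem{FKKM} E.~Feireisl, C.~Klingenberg, O.~Kreml, and S.~Markfelder. On oscillatory solutions to the complete Euler system. \emph{J. Differential Equations} 269:1521--1543, 2020.

\bibitem{FGP} F.~Flandoli, M.~Gubinelli, and E.~Priola. Well-posedness of the transport equation by stochastic perturbation. \emph{Invent. Math.} 180:1--53, 2010.

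\bibitem{FL} F.~Flandoli and D.~Luo. High mode transport noise improves vorticity blow-up control in 3D Navier--Stokes equations. \emph{Probab. Theory Related Fields} 180:309--363, 2021.

\bibitem{GGM} L.~Galeati, F.~Grotto, and M.~Maurelli. Anomalous regularization in Kraichnan's passive scalar model. arXiv:2407.16668.

\bibitem{GK} K.~Gaw\c{e}dzki and A.~Kupiainen. Anomalous scaling of the passive scalar. \emph{Phys. Rev. Lett.} 75:3834--3837, 1995.

\bibitem{Kra} R.~H. Kraichnan. Small-scale structure of a scalar field convected by turbulence. \emph{Phys. Fluids} 11:945--953, 1968.

\bibitem{KR} N.~V. Krylov and B.~L. Rozovskii. Stochastic evolution equations. \emph{J. Soviet Math.} 16:1233--1277, 1981.

\bibitem{RY} D.~Revuz and M.~Yor. \emph{Continuous martingales and Brownian motion}. Third edition, Springer, Berlin, 1999.

\bibitem{Tad} E.~Tadmor. A minimum entropy principle in the gas dynamics equations. \emph{Appl. Numer. Math.} 2:211--219, 1986.

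\end{thebibliography}

\end{document}
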